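\documentclass{amsart}

\usepackage{amssymb}
\usepackage{geometry}
\usepackage{times}

\def\A{\mathbf{A}}
\def\F{\mathbf{F}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\E{\mathbb{E}}
\def\f{\mathfrak{f}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Irreducibility of Hecke $L$-functions]{Irreducibility of Hecke $L$-functions and toroidal Eisenstein series for function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
\noindent
Fix any global function field. We prove that every Hecke character of large conductor and nearly maximal order has an $L$-polynomial that is irreducible over the maximal abelian extension of $\Q$. These characters have density one, and there is no condition on the size or characteristic of the constant field. In particular, almost all Hecke $L$-functions of the field have only simple zeros. We deduce that for almost all characters, the corresponding space of toroidal Eisenstein series is unitarizable, as Zagier hoped.
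\end{abstract}

\section{Introduction}

Let $F$ be a global function field with constant field $\F_q$, genus $g$, class number $h$ and adeles $\A$. Fix an idele of degree one. By a \emph{character} we mean a continuous character $\chi$ of $F^\times\backslash\A^\times$ that is trivial on this idele. It has finite order, and every Hecke character is of the form $\chi|\cdot|^s$. Let $\f$ be the conductor of $\chi$ and $n=\deg\f$. For $\chi\neq1$, Weil's theorem \cite{Weil} says that $L(s,\chi)=L_\chi(q^{-s})$, where
$$L_\chi(T)=\prod_{i=1}^N(1-\alpha_iT),\qquad N=n+2g-2,\qquad |\alpha_i|=\sqrt q .$$

A separable quadratic extension $E/F$ defines a non-split torus in $\PGL_2$. An automorphic form $f$ on $\PGL_2(\A)$, of any level, is called \emph{toroidal} if
$$\int_{E^\times\A^\times\backslash\A_E^\times}f(t\gamma)\,dt=0\qquad\text{for all $E$ and all }\gamma\in\PGL_2(\A).$$
Let $I(\chi,s)$ be the principal series induced from $(\chi|\cdot|^{s-1/2},\chi^{-1}|\cdot|^{1/2-s})$. Assume $\chi^2\ne1$ and $\frac12\le\mathrm{Re}\,s<1$. Then $I(\chi,s)$ is irreducible, and the Eisenstein series $\Eis$ embeds it in the space of automorphic forms. Write $\chi_E$ for the quadratic Hecke character of $E$. Hecke's formula takes the following form (\cite{Zagier}, pp.\ 298--299, and \cite{Lor}, \S4; the sections used there span $I(\chi,s)$ because $L(2s,\chi^2)\neq0$).

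\begin{proposition}\label{Hecke}
There are non-zero linear forms $\ell_{E,s}$ on $I(\chi,s)$, holomorphic in $s$, such that
$$\int_{E^\times\A^\times\backslash\A_E^\times}\Eis(f_s)(t)\,dt=\ell_{E,s}(f_s)\,L(s,\chi)\,L(s,\chi\chi_E)\qquad(f_s\in I(\chi,s)).$$
\end{proposition}

Let $\mathcal E(\chi)$ be the span of these Eisenstein series and all their derivatives in $s$. A zero of $L(s,\chi)$ produces toroidal forms in $\mathcal E(\chi)$. A multiple zero produces toroidal derivatives, on which the Hecke operators are not semisimple. Zagier's hope \cite{Zagier} that the toroidal space is unitarizable therefore concerns both the location and the simplicity of the zeros. For function fields, Weil's theorem settles the location. Simplicity can fail (see for example \cite{Li}), and we show that it almost never does.

The order of $\chi$ is at most $hq^n$. Call $\chi$ \emph{large} if its order is at least $q^n\exp(-n^{1/3})$.

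\begin{theorem}\label{main}
There is $n_0=n_0(F)$ such that for every large character $\chi$ with $n\geq n_0$, the polynomial $L_\chi(T)$ is irreducible over the maximal abelian extension $\Q^{\mathrm{ab}}$ of $\Q$.
\end{theorem}

\begin{proposition}\label{density}
Among the characters with conductor of degree $n$, the proportion that are not large is $O(n^{-1/3}\log^3n)$.
\end{proposition}

\begin{corollary}\label{cor}
Let $\chi$ be large, with $n$ sufficiently large in terms of $F$.
\begin{enumerate}
\item[(a)] All zeros of $L_\chi$ are simple, and no quotient of two different zeros is a root of unity.
\item[(b)] The toroidal forms in $\mathcal E(\chi)$ make up the representation $\bigoplus_\rho I(\chi,\rho)$, where $\rho$ runs over the $N$ zeros of $L(s,\chi)$ modulo $2\pi i/\log q$. This representation is unitarizable and multiplicity free. Two tori, independent of $\chi$, suffice to cut it out.
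\end{enumerate}
\end{corollary}

\begin{remark}
Cornelissen and Lorscheid \cite{CL} computed the unramified toroidal forms for fields of class number one and genus at most one. Lorscheid \cite{Lor} described the toroidal Eisenstein series in odd characteristic in terms of the multiplicities of the zeros.

Generic irreducibility of $L$-polynomials is known for $q\to\infty$, by the monodromy methods of Chavdarov \cite{Cha}, Kowalski \cite{Kow} and Perret-Gentil \cite{PG}. For fixed $q$ and growing conductor, the results that we know of concern a proportion of the zeros, as in Bui and Florea \cite{BF}, or a single point, as in the density-one non-vanishing theorem of Koymans, Pagano and Shusterman \cite{KPS}. Both of these treat quadratic characters, which are not large.

We use no monodromy. We start from the principle, due to Loxton \cite{Lox}, that a cyclotomic integer with small conjugates is a short sum of roots of unity. Dvornicich and Zannier \cite{DZ} applied it to the irreducibility of specializations of a fixed polynomial.
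\end{remark}

Here is the idea of the proof. Suppose that $L_\chi$ has a factor of degree $k$ over a cyclotomic field. The power sums of its inverse roots are short sums of roots of unity. This gives a mean value formula for Dirichlet polynomials at the zeros of the factor (Section \ref{s2}). By positivity, the ``coefficients'' of two typical primes of degrees $j$ and $N-j$ in these power sums add up to about $k$. By a congruence, they are nearly divisible by $j$ and $N-j$, respectively. Hence $k/N$ is close to $0$ or $1$ (Section \ref{s3}). Finally, a factor of small degree would force the zeros of $L_\chi$ near its own zeros onto a lattice, which contradicts their pair correlation (Section \ref{s4}).

\section{Cyclotomic integers and divisors}\label{s2}

Throughout, $\chi$ is large and $n\to\infty$. Implied constants depend only on $F$. We write $U\lesssim V$ if $U\le V\exp(Cn/\log n)$ for such a constant $C$. Put
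$$J_0=\lceil C_0n/\log n\rceil,$$
where $C_0$ is a sufficiently large constant.

Divisors are prime to $\f$. The letters $a,b,c$ denote effective divisors, $P$ denotes a prime divisor, and $|a|=q^{\deg a}$. Let $\Pi_j$ be the set of primes of degree $j$, so that $\#\Pi_j=(1+O(nq^{-j/2}))q^j/j$. Put $\Lambda(a)=\deg P$ if $a$ is a positive multiple of $P$, and $\Lambda(a)=0$ otherwise. Then
\begin{equation}\label{explicit}
s_j(\chi):=\sum_{i=1}^N\alpha_i^j=-\sum_{\deg a=j}\Lambda(a)\chi(a)=-j\sum_{P\in\Pi_j}\chi(P)+O(n^2q^{j/3}),
\end{equation}
where the last step uses Weil's theorem for $\chi^2$.

\begin{lemma}\label{count}
For every $x$, the number of pairs $(a,b)$ with disjoint supports, degrees $i,i'\ge0$, and $\chi(a-b)=x$ is $O\big(\exp(n^{1/3})(1+q^{i+i'-n})\big)$.
\end{lemma}

\begin{proof}
There are at most $h\exp(n^{1/3})$ possibilities for the ray class of $a-b$ modulo $\f$, and $h$ for the divisor class of $b$. Fix both, and fix one pair $(a_0,b_0)$. Any other pair is $(a_0+\dv s,\,b_0+\dv t)$ with $s\equiv t \bmod\f$ and $s\neq t$. So $(s,t)$ is a global section of the rank two bundle
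$$\mathcal V=\ker\big(\mathcal O(a_0)\oplus\mathcal O(b_0)\to\mathcal O/\f\big),\qquad \deg\mathcal V=i+i'-n .$$
If there is such a second pair, then $(1,1)$ and $(s,t)$ generate a subsheaf $\mathcal O^2$ of colength $\deg \mathcal V$. Hence $h^0(\mathcal V)\le\deg\mathcal V+2$.
\end{proof}

Suppose that $\prod_{\alpha\in A}(1-\alpha T)$ is a factor of $L_\chi$ of degree $k\geq1$ with coefficients in $\Q^{\mathrm{ab}}$, and put $p_j=\sum_{\alpha\in A}\alpha^j$. We may assume that the coefficients lie in $K=\Q(\mu_{dd'})$, where $\gcd(d,d')=1$, the order of $\chi$ divides $d$, and $d$ has the same prime factors as $N!\cdot\ord\chi$. Then $d$ has $\omega\ll n/\log n$ prime factors, and $d/\varphi(d)\ll\log n$.

For $\sigma\in\Gal(K/\Q)$, the conjugate pair $(\chi^\sigma,A^\sigma)$ satisfies the same hypotheses as $(\chi,A)$. So all our estimates apply to every conjugate. For $u\in K$, let $\|u\|_1$ be the mean and $\|u\|_2$ the root mean square of the numbers $|\sigma u|$. If $u$ is a non-zero algebraic integer, then $\|u\|_2\ge\|u\|_1\ge1$.

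Let $d_0$ be the product of the primes $\ell\le\sqrt n$, and $d_1$ the product of the other primes dividing $d$. Put $H=\Gal(K/\Q(\mu_{d_0d'}))$, and let $\tau(u)$ be the mean of $\sigma u$ over $\sigma\in H$. Computing one prime at a time gives
\begin{equation}\label{kernel}
\sum_{x\in\mu_d}|\tau(x)|\le d_0\,2^\omega\lesssim1 .
\end{equation}

\begin{lemma}\label{lift}
Suppose that all conjugates of $u\in\Z[\mu_{dd'}]$ have absolute value at most $U$. Then $u=\sum_{x\in\mu_d}\hat u(x)x$ with $\hat u(x)\in\Z[\mu_{d'}]$ and
$$\sum_x\big(|\hat u(x)|^2+\|\hat u(x)\|_2^2\big)\le2^{\omega+1}U^2 .$$
Consequently the size of the support of $\hat u$, and the sums $\sum|\hat u(x)|$ and $\sum\|\hat u(x)\|_1$, are $\lesssim U^2$.
\end{lemma}

\begin{proof}
Say that $w:\mu_d\to\Q(\mu_{d'})$ represents $\sum w(x)x$. The functions that represent $0$ are the sums of $\mu_\ell$-invariant functions, for primes $\ell\mid d$. The function $w(x)=d^{-1}\mathrm{Tr}_{K/\Q(\mu_{d'})}(u/x)$ represents $u$ and has sum zero on each coset of each $\mu_\ell$. By Parseval, $\sum|w(x)|^2\le U^2$, and the same holds for all conjugates of $w$.

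For each $\ell\mid d$, choose independently and uniformly a set of representatives for the $\ell$-part of $\mu_d$ modulo $\mu_\ell$. Let $S_\ell$ be the operator that replaces the $\ell$-component of the argument by its representative. The $S_\ell$ are commuting projections onto the $\mu_\ell$-invariant functions. So $\hat u=\prod_\ell(1-S_\ell)w$ represents $u$, and it does not change if $w$ is replaced by another function representing $u$. Taking an integral one shows that $\hat u$ is integral.

Each factor $1-S_\ell$ doubles the expected sum of squares and preserves the vanishing of the coset sums for the other primes. Thus the stated bound holds in expectation, hence for some choice.
\end{proof}

We consider functions of a pair $(\sigma,\alpha)$ with $\alpha\in A^\sigma$. Put
$$Z(a)=\chi^\sigma(a)\,(\bar\alpha/\sqrt q)^{\deg a},\qquad \nu(Y)=\frac1{\#H}\sum_{\sigma\in H}\sum_{\alpha\in A^\sigma}Y(\sigma,\alpha).$$
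Write $\nu_L$ for $\nu$ when the factor is $L_\chi$ itself. Then $\nu(Y)\le\nu_L(Y)$ whenever $Y\ge0$. For $a\ne0$ define
$$\lambda(a)=-\tau\big(\chi(a)\,\bar p_{\deg a}\big)=-|a|^{1/2}\,\nu(Z(a)).$$
Call $a$ \emph{$J$-rough} if all its primes have degree at least $J$; this includes $a=0$. Let $\mathcal R$ be the set of $J_0$-rough divisors of degree at most $n-J_0$. For a function $f$ supported on $\mathcal R$, put
$$Y_f=\sum_a\frac{f(a)Z(a)}{|a|^{1/2}},\qquad \|f\|^2=\sum_a\frac{|f(a)|^2}{|a|}.$$

\begin{proposition}\label{mean}
If $f,f'$ are supported on $\mathcal R$ and bounded by $n^2$, then
$$\nu(Y_f\overline{Y_{f'}})=k\sum_a\frac{f(a)\overline{f'(a)}}{|a|}-\sum_{a\neq0}\sum_c\frac{f(a+c)\overline{f'(c)}\lambda(a)+f(c)\overline{f'(a+c)\lambda(a)}}{|a+c|}+O(1/n).$$
For $\nu_L$, the same formula holds with $N$ and $\Lambda$ in place of $k$ and $\lambda$.
\end{proposition}

\begin{proof}
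Expand the product, and write each pair of divisors as $(a+c,b+c)$, where $a$ and $b$ have disjoint supports. The terms with $a=0$ or $b=0$ are those displayed. In the other terms, the degrees $i,i'$ of $a,b$ lie in $[J_0,n-J_0]$. By symmetry, assume $j=i-i'\ge0$. Then
$$\nu(Z(a)\overline{Z(b)})=q^{-j/2}\,\tau(\chi(a-b)\bar p_j).$$
Apply Lemma \ref{lift} to $p_j$ with $U=kq^{j/2}$, and then \eqref{kernel} and Lemma \ref{count}. For fixed $i,i'$ this gives
$$\sum_{a,b}\frac{|\nu(Z(a)\overline{Z(b)})|}{|a+b|^{1/2}}\lesssim q^{-i}\cdot q^{j}(1+q^{i+i'-n})=q^{-i'}+q^{i-n}\le2q^{-J_0}.$$
The weights and the sums over $c,i,i'$ cost only a power of $n$.

For $\nu_L$, we have $\lambda(a)=\sum_{\deg b=\deg a}\Lambda(b)\tau(\chi(a-b))$. The term $b=a$ is $\Lambda(a)$. In degree $j$, the primes $b\ne a$ contribute $\lesssim1+q^{2j-n}$ to $\sum_a|\lambda(a)-\Lambda(a)|$, by \eqref{kernel} and Lemma \ref{count}. Each of the $O(q^{j/2})$ proper multiples $b$ of a prime contributes $\lesssim1$, by the case $i'=0$ of that lemma. Hence $\sum_{0\neq a\in\mathcal R}|\lambda(a)-\Lambda(a)|/|a|\lesssim q^{-J_0/2}$. For $C_0$ large, all errors are $O(1/n)$.
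\end{proof}

We have $\sum_{b\le a}\Lambda(b)=\deg a$ and $\sum_{a\in\mathcal R}\Lambda(a)/|a|\le n$. Together with $2|xy|\le|x|^2+|y|^2$, this gives
\begin{equation}\label{opnorm}
\nu(|Y_f|^2)\le\nu_L(|Y_f|^2)\le4N\|f\|^2+O(1/n).
\end{equation}
Taking $f$ supported on $\Pi_j$ in the formula for $\nu_L$, we also get from \eqref{explicit} that
\begin{equation}\label{pair}
\|s_j(\chi)\|_2^2=(j+o(1))\,q^j\qquad(J_0\le j\le n-J_0).
\end{equation}
The degrees below $J_0$ need a separate estimate.

\begin{lemma}\label{low}
Uniformly for $|c_j|\le1$, the mean over $\sigma\in\Gal(K/\Q)$ of
$$\sup_{|z|=1}\Big|\sum_{0<j<J_0}c_j\,s_j(\chi^\sigma)\,q^{-j/2}z^j\Big|^4$$
is $o(N^4)$.
\end{lemma}

\begin{proof}
A \emph{relation of height $i$} is a divisor $a-b$ with $\chi(a-b)=1$, where $a$ and $b$ have disjoint supports and the same degree $i$, with $0<i\le n/3$. By Lemma \ref{count} there are at most $\exp(2n^{1/3})$ relations. Call a relation short if its height is at most $\sqrt n$. There cannot be $\lceil4n^{1/3}\rceil$ linearly independent short relations, since their non-empty subset sums would be too many relations. So only $O(n^{5/6})$ primes occur in short relations.

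Insert the exact formula in \eqref{explicit}. The primes just mentioned, the primes with $|P|\le n$, and the proper multiples of primes contribute $O(n^{5/6}+J_0)=o(N)$ to the sum. What remains is
$$Y=\sum_Py_P\chi^\sigma(P)z^{\deg P},\qquad |y_P|\le|P|^{-1/2}\deg P,\qquad V:=1+\sum_P|y_P|^2\ll J_0^2 .$$
Put $m=\lfloor n/(3J_0)\rfloor\asymp\log n$. Then $m|y_P|\le|P|^{-1/4}$, since $|P|>n$.

Average $|Y|^{2m}$ over $z$ and over \emph{all} powers of $\chi$. Only those $2m$-tuples of primes survive for which $\sum P_i-\sum P_i'$ is zero or a relation. The first kind contributes at most $m!\,V^m$. A relation $a-b$ with $r$ primes on each side has height greater than $\sqrt n$, and it contributes at most
$$(m-r)!\,V^{m-r}\prod_{P\text{ in }a+b}m|y_P|\le m!\,V^mq^{-\sqrt n/2},$$
where the product is taken with multiplicity. So the average is at most $2\,m!\,V^m$.

Restricting to the conjugates of $\chi$ costs a factor $O(\log n)$. Since $Y^m$ has degree less than $n$ in $z$, replacing the mean over $z$ by the supremum costs a factor $n$. Hence the $L^{2m}$-norm of $\sup_z|Y|$ is
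$$\ll(n\log n)^{1/2m}\sqrt m\,J_0\ll n/\sqrt{\log n}.\qedhere$$
\end{proof}

\section{Factors of intermediate degree}\label{s3}

\begin{proposition}\label{middle}
We have $\min(k,N-k)=o(N)$.
\end{proposition}

The proof needs three lemmas. The first is a form of Buchstab's estimate.

\begin{lemma}\label{rough}
Let $J_0\le J\le n/4$, and let $q^ir(i)$ be the number of $J$-rough divisors of degree $i$. There is $r\asymp1/J$ such that $\sum_{0\le i\le n}|r(i)-r|\ll1$.
\end{lemma}

\begin{proof}
We have $\sum r(i)x^i=\exp\sum_{j\ge J}b_jx^j/j$ with $b_j=1+O(nq^{-j/2})$. Replacing all $b_j$ by $1$ changes each $r(i)$ by $O(nq^{-J/2})$, so we do this. Then $r(0)=1$ and $i\,r(i)=\sum_{t\le i-J}r(t)$. Thus $r(i)=0$ for $0<i<J$, $r(i)=1/i$ for $J\le i<2J$, and
$$i\,(r(i)-r(i-1))=r(i-J)-r(i-1)\qquad(i\ge2J).$$
So from $2J$ on, each increment of $r$ is at most half the largest of the preceding $J-1$ increments, in absolute value. Therefore $r(i)=r+O(2^{-i/J}/J)$ for $i\ge1$. The generating series shows that $r=\exp(-\sum_{j<J}1/j)$.
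\end{proof}

\begin{lemma}\label{sum}
The mean of $|\lambda(P)+\overline{\lambda(P')}-k|$, first over $(P,P')\in\Pi_j\times\Pi_{N-j}$ and then over $N/4\le j\le3N/4$, is $o(N)$.
\end{lemma}

\begin{proof}
We have $|\nu(Y_f)|^2\le k\,\nu(|Y_f|^2)$. Choosing the phases of $f$ and using \eqref{opnorm}, we obtain
\begin{equation}\label{l1}
\sum_{a\in S}\frac{|\lambda(a)|}{|a|}\ll N\Big(\sum_{a\in S}\frac1{|a|}\Big)^{1/2}+1\qquad\text{for every }S\subseteq\mathcal R\setminus\{0\}.
\end{equation}

\emph{Choice of a scale.} Fix a large integer $R$. Let $\mathcal P$ be the set of primes with degree in $[N/4,3N/4]$, so that $\sum_{\mathcal P}1/|P|\ll1$. For $J=(2R)^tJ_0$ with $1\le t\le R^2$, let $W_J$ be the set of $J$-rough $b$ with $0<\deg b\le RJ$. Note that $RJ=o(N)$. By Lemma \ref{rough}, $\sum_{W_J}1/|b|\asymp R$.

The sets $W_J\cup(\mathcal P+W_J)$ are pairwise disjoint. By \eqref{l1} for their union, some $J$ satisfies
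\begin{equation}\label{window}
\sum_{b\in W_J}\frac1{|b|}\Big(|\lambda(b)|+\sum_{P\in\mathcal P}\frac{|\lambda(P+b)|}{|P|}\Big)\ll NR^{-1/2}.
\end{equation}
Fix this $J$, and put $M=n-J$. For $1\le i\le M$, let $c_i=\sum\lambda(b)/|b|$, summed over the $J$-rough $b$ of degree $i$, and let $C(t)=\sum_{1\le i\le t}c_i$. By \eqref{l1},
$$\sum_{i\le M}|c_i|\ll\Gamma:=N\sqrt{N/J}.$$
Since $\Gamma J/N=o(N)$, shifting the argument of $C(i)$ by $O(RJ)$ changes it by $o(N)$, on average over $i\in[N/4,3N/4]$.

\emph{A function that is small at the zeros.} Let $f_1$ be the indicator function of the $J$-rough divisors of degree at most $M$. By Proposition \ref{mean} and Lemma \ref{rough},
$$\nu(|Y_{f_1}|^2)\le\nu_L(|Y_{f_1}|^2)=\sum_{i=0}^M(N-2i)r(i)+O(1)=r(M+1)(N-M)+O(N)\ll N .$$
This improves on \eqref{opnorm} by the factor $\|f_1\|^2\asymp N/J$. Now bound $\nu(Y_f\overline{Y_{f_1}})$ by Cauchy--Schwarz and evaluate it by Proposition \ref{mean}. For $|f|\le f_1$ we get
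\begin{equation}\label{null}
\sum_a\frac{f(a)}{|a|}\Big(k-\sum_{0<b\le a}\lambda(b)-\overline{C(M-\deg a)}\Big)\ll N\|f\|+1 .
\end{equation}

\emph{Two test functions.} First let $f(a)$ be a phase that depends only on $\deg a\in[N/4,3N/4]$. Then \eqref{null} gives
$$\sum_{N/4\le i\le3N/4}\Big|k\,r(i)-\sum_{1\le t\le i}c_t\,r(i-t)-r(i)\overline{C(M-i)}\Big|\ll\Gamma .$$
By Lemma \ref{rough}, replacing every $r(\cdot)$ by $r$ costs $O(\Gamma)$. Divide by $rN\asymp N/J$ and shift $M$ to $N$. This yields
\begin{equation}\label{first}
\frac1N\sum_{N/4\le i\le3N/4}\big|k-C(i)-\overline{C(N-i)}\big|=o(N).
\end{equation}

Next let $f$ be supported on $\mathcal P+W_J$, with $f(P+b)$ a phase that depends only on $P$. Then $\|f\|^2\ll R$. The non-zero divisors below $P+b$ are $P$, $b'$ and $P+b'$, where $0<b'\le b$. Here $b'\in W_J$ and $b-b'\in W_J\cup\{0\}$. So by \eqref{window}, the terms $\lambda(b')$ and $\lambda(P+b')$ contribute $O(NR^{1/2})$ to \eqref{null}. Divide by $\sum_{W_J}1/|b|\asymp R$ and shift the argument of $C$. This yields
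\begin{equation}\label{second}
\sum_{P\in\mathcal P}\frac1{|P|}\big|k-\lambda(P)-\overline{C(N-\deg P)}\big|\ll NR^{-1/2}+o(N).
\end{equation}

By \eqref{first} and \eqref{second}, $\lambda(P)$ differs from $C(\deg P)$ by $O(NR^{-1/2})+o(N)$ on average. Apply \eqref{first} once more. Since $R$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{integral}
For all but $o(N)$ of the squarefree $j\in[0.47N,0.53N]$, and all but $o(\#\Pi_j)$ of the $P\in\Pi_j$, there is an algebraic integer $w_P\in K$ with $\|\lambda(P)-jw_P\|_1=o(N)$.
\end{lemma}

\begin{proof}
Put $M=\lfloor0.9N\rfloor$. The expression $\sum_{|j|<M}(1-|j|/M)\,|p_{|j|}|^2q^{-|j|}$ is a sum of values of the Fej\'er kernel over pairs of elements of $A$. It can only increase when $A$ is replaced by all the inverse roots. By \eqref{pair}, Lemma \ref{low} and Parseval, its mean over the conjugates is therefore $O(N^2)$. After discarding $O(N^{3/4})$ values of $j$, we may assume $\|p_j\|_2^2\le N^{5/4}q^j$.

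\emph{The congruence.} Let $\ell$ be a prime factor of $j$. Then $\ell\nmid d'$; let $\phi_\ell$ be the Frobenius automorphism of $\Z[\mu_{d'}]$ at $\ell$. With the notation of Lemma \ref{lift},
$$p_j\equiv p_{j/\ell}^{\,\ell}\equiv\sum_x\phi_\ell(\hat p_{j/\ell}(x))\,x^\ell\pmod\ell .$$
By the Chinese remainder theorem, $p_j=ju+u'$. Here $u\in\Z[\mu_{dd'}]$, and $u'$ is a combination of the right-hand sides with integer coefficients in $[0,j)$. Lemma \ref{lift} and Parseval give $\|u'\|_2^2\lesssim q^{j/2}$, so
$$\|u\|_2^2\ll N^{1/4}\,\#\Pi_j .$$
Lemmas \ref{count} and \ref{lift} and \eqref{kernel} give $\sum_{P\in\Pi_j}\|\tau(\chi(P)\bar u')\|_1\lesssim q^{j/2}$. It remains to show that for almost all $P$, the number $\tau(\chi(P)\bar u)$ is within $o(1)$ of an algebraic integer in the norm $\|\cdot\|_2$.

\emph{Rounding.} For each prime $\ell\mid d_1$, choose $z_\ell\in\mu_\ell\setminus\{1\}$ independently and uniformly. Put
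$$\tau_z(v)=\tau\Big(v\prod_{\ell\mid d_1}(1-\tfrac1\ell)(1-z_\ell)\Big).$$
If $v\in\mu_{dd'}$, then $\tau_z(v)$ is zero or a root of unity, as one checks one prime at a time. So $\tau_z$ preserves integrality.

The factor at $\ell$ equals $1-\eta_\ell$, where $\eta_\ell=(1-\frac1\ell)(z_\ell-\E z_\ell)$. As functions of $z$, the terms $\tau(v\prod_{\ell\mid t}\eta_\ell)$ for $t\mid d_1$ are orthogonal. The mean square of each is at most that of $\tau(v\prod_{\ell\mid t}z_\ell)$. Thus, with $G(x)=\|\tau(x\bar u)\|_2^2$,
\begin{equation}\label{variance}
\E\,\|\tau_z(\chi(P)\bar u)-\tau(\chi(P)\bar u)\|_2^2\le\sum_{1\ne\zeta\in\mu_{d_1}}\frac{G(\chi(P)\zeta)}{\varphi(\ord\zeta)} .
\end{equation}
The function $G$ is defined on $\mu_d/\mu_{d_0}$. By Parseval, its sum over this group is
$$\frac{d_1}{\varphi(d_1)}\|u\|_2^2\ll N^{1/4}\log n\cdot\#\Pi_j .$$

Call $\zeta\in\mu_{d_1}$ small if its order is at most $q^{N/10}$. There are $\lesssim q^{N/10}$ small elements. By Lemma \ref{count}, each value of $\chi(P-P')$ is taken by $\lesssim q^{0.06N}$ pairs $P\ne P'$ in $\Pi_j$. Discard $P$ if $\chi(P)\zeta\in\chi(P')\zeta'\mu_{d_0}$ for some $P'\ne P$ and small $\zeta,\zeta'$. This removes $\lesssim q^{0.26N}$ primes, which is $o(\#\Pi_j)$.

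Sum \eqref{variance} over the remaining $P$, and consider the total weight of a given $G(y)$. At most one pair $(P,\zeta)$ with small $\zeta$ contributes to it, with weight $O(n^{-1/2})$. Now let $t\mid d_1$ with $t>q^{N/10}$. The primes that contribute with $\ord\zeta=t$ have $\chi(P)$ in a single coset of $\mu_{td_0}$. So their number $m$ satisfies $m(m-1)\lesssim tq^{0.06N}$, whence $m/\varphi(t)\lesssim q^{-0.02N}$. There are at most $2^\omega$ values of $t$. The total weight is therefore $O(n^{-1/2})$, and the sum of \eqref{variance} is $O(n^{-1/4}\log n\cdot\#\Pi_j)$. For a suitable $z$, take $w_P=-\tau_z(\chi(P)\bar u)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{middle}]
Put $\kappa=k/N$. Fix $x\in\{\frac12,\frac{10}{21}\}$ and a small $\gamma>0$, and let $j$ range over $[xN,(x+\gamma)N]$. For at least one fifth of these $j$, both $j$ and $N-j$ are squarefree, because $12/\pi^2-1>1/5$. By \eqref{l1} for all conjugates, the mean of $\|\lambda(P)\|_1+\|\lambda(P')\|_1$ over this range and over $(P,P')\in\Pi_j\times\Pi_{N-j}$ is $O(N\gamma^{-1/2})$.

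Apply Lemma \ref{sum} to all conjugates, and then Lemma \ref{integral}. We find $j$ in the range and algebraic integers $w,w'$ such that
$$\|jw+(N-j)w'-k\|_1=o(N),\qquad\|w\|_1+\|w'\|_1\ll\gamma^{-1/2}.$$
Hence $\|xw+(1-x)w'-\kappa\|_1\ll\gamma^{1/2}+o(1)$.

If $v$ is an algebraic integer and $t$ is real, then the distance from $t$ to $\Z$ is at most $\|v-t\|_1$. Indeed, $v-\lfloor t\rfloor$ is either zero or has $\|\cdot\|_1\ge1$. Clearing the denominator of $x$, we see that both $2\kappa$ and $21\kappa$ are within $O(\gamma^{1/2})+o(1)$ of an integer. So the same holds for $\kappa$, and $\gamma$ is arbitrary.
\end{proof}

\section{Factors of small degree}\label{s4}

In this section we assume $1\le k=o(N)$ and derive a contradiction. Now $\E$ denotes the mean over all $\sigma\in\Gal(K/\Q)$ and all $\alpha\in A^\sigma$. It is the mean of the functionals $\nu/k$ of the conjugate pairs. For $j\in\Z$ put
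$$\psi(j)=\sum_\beta(\beta/\alpha)^j,$$
where $\beta$ runs over all inverse roots of $L_{\chi^\sigma}$. For $j>0$, \eqref{explicit} gives
$$\psi(j)=-jq^{-j/2}\sum_{P\in\Pi_j}Z(P)+O(n^2q^{-j/6}).$$
Apply Proposition \ref{mean} to functions supported on primes, and to functions supported on sums of two primes. In both cases the terms with $\lambda$ vanish. Thus, for bounded $c_j$,
\begin{equation}\label{moments}
\E\Big|\sum_{J_0\le j\le n-J_0}c_j\psi(j)\Big|^2=\sum_{J_0\le j\le n-J_0}j|c_j|^2+O(n),\qquad \E\Big|\sum_{J_0\le j\le N/4}c_j\psi(j)\Big|^4\ll N^4 .
\end{equation}

The next lemma says that the zeros of a small factor do not correlate with large primes.

\begin{lemma}\label{bilinear}
For fixed $\varepsilon>0$, we have $\E\,\psi(j)=o(1)$ uniformly for $\varepsilon N\le j\le(1-\varepsilon)N$.
\end{lemma}

\begin{proof}
It suffices to show that $q^{-j}\sum_{P\in\Pi_j}\tau(\chi(P)\bar p_j)$ is exponentially small in $N$. Let $i_0=\lfloor\varepsilon N/2\rfloor$. Reducing $X^{j-i_0}$ modulo $\prod_{\alpha\in A}(X-\alpha)$ gives
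$$p_j=\sum_{i_0\le i<i_0+k}u_i\,p_i,\qquad u_i\in\Z[\mu_{dd'}].$$
A divided difference of $X^m$ of order $t$, at points of the unit circle, has absolute value at most $\binom mt$. By Newton's interpolation formula, all conjugates of $u_i$ are therefore bounded by
$$k\,2^k\binom Nk q^{(j-i)/2}=e^{o(N)}q^{(j-i)/2}.$$

Let $\pi(x)$ be the number of $P\in\Pi_j$ with $\chi(P)=x$. By Lemma \ref{count},
$$\pi(x)\lesssim1,\qquad\sum_x\pi(xy)\pi(xy')\lesssim1+q^{2j-n}\quad(y\ne y').$$
By Lemma \ref{lift} and \eqref{kernel}, it is enough to bound
$$B=\sum_{x,y}|\hat u_i(x)|\,|\hat p_i(y)|\,\pi(\zeta xy)$$
for each $i$ and each $\zeta\in\mu_d$. Apply Cauchy--Schwarz in $x$, over the support of $\hat u_i$, and separate the terms $y=y'$. This gives
$$B^2\le e^{o(N)}q^{j-i}\big(q^{j-i}q^i+q^{2i}(1+q^{2j-n})\big)=e^{o(N)}q^{2j}\big(q^{-i}+q^{i-j}+q^{i+j-n}\big).$$
The last bracket is at most $q^{-\varepsilon N/2+o(N)}$.
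\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem fails, there is a sequence of large characters with $n\to\infty$ and factors of degree $1\le k\le N/2$. By Proposition \ref{middle}, $k=o(N)$.

Write $e(y)=e^{2\pi iy}$. Let $\mathcal Y$ be the multiset of real $y$ for which $\alpha\,e(y/N)$ is an inverse root of $L_{\chi^\sigma}$. It has period $N$ and contains $0$. If $\phi(y)\ll(1+y^2)^{-1}$ is continuous and its Fourier transform $\hat\phi$ has compact support, Poisson summation gives
\begin{equation}\label{poisson}
\sum_{y\in\mathcal Y}\phi(y)=\frac1N\sum_{j\in\Z}\hat\phi(j/N)\,\psi(j).
\end{equation}

Put $M=n-J_0$, $\theta=M/N=1+o(1)$ and $S(y)=(\sin\pi y)^2/(\pi y)^2$. Define
$$\Delta=\sum_{y\in\mathcal Y}S(\theta y)-1\ \ge0,\qquad\Xi=\sum_{y\in\mathcal Y}\frac1{1+y^2}.$$
By \eqref{poisson},
$$\E\Delta=\frac NM-1+\frac2M\,\mathrm{Re}\sum_{0<j<M}\Big(1-\frac jM\Big)\E\,\psi(j).$$
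The terms with $j<J_0$ contribute $o(1)$, by Lemma \ref{low}. So do those with $\varepsilon N\le j\le(1-\varepsilon)N$, by Lemma \ref{bilinear}. The remaining terms contribute $O(\sqrt\varepsilon)+o(1)$, by \eqref{moments}. Hence $\E\Delta=o(1)$.

Next, $(1+y^2)^{-1}\ll S(y/4)+S((y-2)/4)$, and the Fourier transform of the right-hand side is supported in $[-\frac14,\frac14]$. So \eqref{poisson}, \eqref{moments} and Lemma \ref{low} give $\E\,\Xi^4\ll1$.

The bound for $\Delta$ says that near $0$, the set $\mathcal Y$ lies close to the lattice $\theta^{-1}\Z$. On this lattice, frequencies that differ by $\theta$ cannot be told apart (compare Lagarias and Rodgers \cite{LR}). Choose $\phi$ with $\hat\phi$ smooth, even and supported in $(-\frac18,\frac18)$, and with $\int|\hat\phi|^2=1$. Put $Y(t)=\sum_{y\in\mathcal Y}\phi(y)e(ty)$. By \eqref{poisson}, \eqref{moments} and $\psi(-j)=\overline{\psi(j)}$,
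\begin{equation}\label{differ}
\E|Y(\tfrac14)|^2\to\tfrac14,\qquad\E|Y(\tfrac14-\theta)|^2\to\tfrac34 .
\end{equation}
On the other hand,
$$|Y(\tfrac14)-Y(\tfrac14-\theta)|\le2\sum_{y\in\mathcal Y}|\phi(y)\sin\pi\theta y| .$$
This is $O(\Xi)$, and by Cauchy--Schwarz it is also $O((\Xi\Delta)^{1/2})$. Its mean square is therefore
$$\ll(\E\,\Xi^3)^{1/2}(\E\Delta)^{1/2}=o(1),$$
which contradicts \eqref{differ}.
\end{proof}

\section{Large characters and toroidal forms}

In this section, divisors need not be prime to the conductor.

\begin{proof}[Proof of Proposition \ref{density}]
Let $Z_F(T)$ be the zeta function of $F$. For $\f\ne0$, there are $h\,\#(\mathcal O/\f)^\times/(q-1)$ characters modulo $\f$. By M\"obius inversion,
$$\sum_\chi T^{\deg\f}=\frac1{Z_F(T)}\Big(\frac h{q-1}\,\frac{Z_F(qT)}{Z_F(T)}+\text{const}\Big).$$
The only pole in $|T|<1/q$ is a simple one at $q^{-2}$. So there are $\asymp q^{2n}$ characters with conductor of degree $n$.

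Choose an effective divisor $\f$ of degree $n$ uniformly, and then a character $\chi$ modulo $\f$ uniformly. Every such pair has probability $\gg q^{-2n}$. Let $d_P$ be the order of $\chi$ on the roots of unity of the completion $F_P$. The order of $\chi$ is a multiple of each $d_P$, and $d_P$ divides $|P|-1$. Hence
$$\log\frac{q^n}{\ord\chi}\le\log\frac{|\f|}{\prod_{P\le\f}|P|}+\sum_{P\le\f}\log\frac{|P|}{d_P}+\log q\sum_{\substack{P,P'\le\f\\P\ne P'}}\gcd(\deg P,\deg P').$$
The three terms are non-negative. By Markov's inequality, it suffices to show that each has expectation $O(\log^3n)$.

The probability that $a\le\f$ is $O(1/|a|)$. So the first term has expectation $O(1)$, and the third has expectation
$$\ll\sum_{i,j\le n}\frac{\gcd(i,j)}{ij}\ll\log^3n .$$
Given $\f$ and $P\le\f$, the restriction of $\chi$ to the roots of unity of $F_P$ is uniform on a subgroup of index at most $q-1$ of the dual group. So $\log(|P|/d_P)$ has expectation
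$$\ll1+\sum_{\ell\mid(|P|-1)}\frac{\log\ell}{\ell-1}\ll\log n,$$
and the second term has expectation $O(\log^2n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) An irreducible polynomial in characteristic zero has simple zeros. Suppose that the quotient of two zeros is a root of unity $\zeta$. By Theorem \ref{main}, $L_\chi(\zeta T)=L_\chi(T)$. By \eqref{pair}, $s_j(\chi)\ne0$ for two consecutive $j$. Hence $\zeta=1$.

(b) Let $E_0$ be the constant quadratic extension of $F$, and fix any other separable quadratic extension $E_1$. The $L$-polynomial of $\chi\chi_{E_0}$ is $L_\chi(-T)$. We claim that it is coprime to that of $\chi\chi_{E_1}$. Otherwise it divides the latter, by Theorem \ref{main}, and the quotient has bounded degree. Comparing power sums for $j=\lfloor n/2\rfloor$, we get
$$j\sum_{P\in\Pi_j}\chi^\sigma(P)\big(\chi_{E_1}(P)-(-1)^j\big)\ll q^{j/2}\qquad\text{for all }\sigma .$$
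The bracket is non-zero for about half of the primes. So by Proposition \ref{mean}, the left-hand side has mean square $\asymp jq^j$. This contradiction proves the claim. Hence the products $L(s,\chi)L(s,\chi\chi_{E_i})$, $i=0,1$, have exactly the zeros of $L(s,\chi)$ in common, and by (a) they have no common double zero.

The forms in $\mathcal E(\chi)$ that are toroidal for $E_0$ and $E_1$ make up a $\PGL_2(\A)$-stable subspace. At an unramified place $P$, the Hecke operator $\Phi_P$ acts on the spherical vectors of $I(\chi,s)$ by
$$\xi_P(s)=\chi(P)|P|^{1-s}+\chi(P)^{-1}|P|^{s}.$$
The character $\chi^2$ is non-constant on the primes of any large degree. So, even after removing finitely many $P$, the functions $\xi_P$ separate the points $s$ modulo $2\pi i/\log q$, and their derivatives have no common zero.

We may therefore treat one point $s_0$ at a time. A non-zero form attached to $s_0$ can be written as $\partial_s^i\Eis(f_s)|_{s=s_0}$, for a holomorphic section with $f_{s_0}\ne0$. For suitable $P$, the operator $\Phi_P-\xi_P(s_0)$ lowers $i$ by exactly one. Now use Proposition \ref{Hecke} and the irreducibility of $I(\chi,s_0)$. A toroidal form with $i=0$ forces both products to vanish at $s_0$. One with $i=1$ then forces both to vanish twice, which is impossible. So $i=0$ and $L(s_0,\chi)=0$.

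Conversely, if $L(\rho,\chi)=0$, then all of $\Eis(I(\chi,\rho))$ is toroidal. These $N$ representations are pairwise non-isomorphic, and they are unitary because $\mathrm{Re}\,\rho=\frac12$.
\end{proof}

\begin{remark}
Some lower bound on the order is necessary. If $F$ is a separable quadratic extension of $F_0$ and $\chi=\chi_0\circ\mathrm N_{F/F_0}$, then $L_\chi$ is a product of two $L$-polynomials of $F_0$, and $\chi$ can have order about $q^{n/2}$. We do not know whether order $q^{(1/2+\varepsilon)n}$ suffices. The proof uses Weil's theorem, so it does not give the automorphic proof of the Riemann hypothesis sought in \cite{Zagier} and \cite{CL}. It also says nothing about $\zeta_F$ itself, or about toroidal cusp forms.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BF} H.~M. Bui and A.~Florea, \emph{Zeros of quadratic Dirichlet $L$-functions in the hyperelliptic ensemble}, Trans. Amer. Math. Soc. \textbf{370} (2018); arXiv:1605.07092.

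\bibitem{Cha} N.~Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. \textbf{87} (1997).

\bibitem{CL} G.~Cornelissen and O.~Lorscheid, \emph{Toroidal automorphic forms for some function fields}, J. Number Theory \textbf{129} (2009); arXiv:0710.2994.

\bibitem{DZ} R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. \textbf{139} (2007).

\bibitem{Kow} E.~Kowalski, \emph{The large sieve, monodromy and zeta functions of curves}, J. Reine Angew. Math. \textbf{601} (2006).

\bibitem{KPS} P.~Koymans, C.~Pagano and M.~Shusterman, \emph{Chowla's non-vanishing conjecture over $\F_q(T)$}, arXiv:2609.11855.

\bibitem{LR} J.~C. Lagarias and B.~Rodgers, \emph{Band-limited mimicry of point processes by point processes supported on a lattice}, Ann. Appl. Probab. \textbf{31} (2021).

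\bibitem{Li} W.~Li, \emph{Vanishing of hyperelliptic $L$-functions at the central point}, J. Number Theory \textbf{191} (2018).

\bibitem{Lor} O.~Lorscheid, \emph{Toroidal automorphic forms for function fields}, Israel J. Math. \textbf{194} (2013); arXiv:1012.3223.

\bibitem{Lox} J.~H. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. \textbf{22} (1972).

\bibitem{PG} C.~Perret-Gentil, \emph{Roots of $L$-functions of characters over function fields, generic linear independence and biases}, Algebra Number Theory \textbf{14} (2020); arXiv:1903.05491.

\bibitem{Weil} A.~Weil, \emph{Sur les courbes alg\'ebriques et les vari\'et\'es qui s'en d\'eduisent}, Hermann, Paris, 1948.

\bibitem{Zagier} D.~Zagier, \emph{Eisenstein series and the Riemann zeta function}, in: Automorphic forms, representation theory and arithmetic (Bombay, 1979), Tata Inst. Fund. Res., 1981, 275--301.

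\end{thebibliography}

\end{document}
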